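\documentclass{amsart}
\usepackage{amssymb}
\title{ACH-Einstein fillings of almost contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbW}{\mathbb{W}}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\Ro}{\mathring{R}}

\begin{document}

\begin{abstract}
We study the global existence problem for asymptotically complex hyperbolic (ACH) Einstein metrics. It is shown that every homotopy class of almost contact structures on a closed connected manifold of dimension at least five contains the CR infinity of a complete ACH-Einstein manifold. This answers a question of Biquard and Rollin in these dimensions. We also construct ACH-Einstein metrics on every compact almost complex manifold of dimension at least six that is 2-connected relative to its boundary, and on disc bundles of high degree over arbitrary closed integral almost K\"ahler manifolds.
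\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An asymptotically complex hyperbolic (ACH) metric is a complete metric on the interior of a compact manifold-with-boundary whose behavior at infinity is modeled on the complex hyperbolic space. The notion goes back to Epstein, Melrose and Mendoza \cite{EMM}. Such a metric induces a partially integrable almost CR structure on the boundary, its CR infinity. In this paper we determine which closed connected manifolds of dimension at least five bound ACH-Einstein manifolds.

The classical examples are the K\"ahler--Einstein metrics of Cheng and Yau on strictly pseudoconvex domains \cite{CY,vC}. Their CR infinities are integrable, and in dimension at least five integrability restricts the topology. A torus, for instance, carries no integrable strictly pseudoconvex CR structure in these dimensions \cite{P}.

Biquard \cite{Bi} showed that the Einstein equation does not require integrability, by filling all partially integrable structures close to the standard sphere. Matsumoto solved the equation formally for an arbitrary CR infinity \cite{M1}, and extended the perturbation theorem to strictly pseudoconvex domains in Stein manifolds of complex dimension at least three \cite{M2}. In real dimension four there are also self-dual examples \cite{CS}. Biquard and Rollin \cite{BR} proved that 1-handles can be attached to nondegenerate ACH-Einstein manifolds, and asked which manifolds carry a CR structure arising as the infinity of an ACH-Einstein metric. The related problem of filling structures far from the known ones is raised in \cite{M3}.

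We fix the terminology. Let $M$ be a closed $(2n+1)$-dimensional manifold, $H=\ker\theta$ a cooriented contact distribution, and $J$ a complex structure on $H$ for which $h=d\theta(\cdot,J\cdot)$ is symmetric and positive definite. The pair $(H,J)$ is a \emph{strictly pseudoconvex partially integrable almost CR structure}. We extend $h$ by zero on the Reeb vector field and set
\begin{equation}\label{eq:model}
 g_{\theta,J}=\frac{dy^2}{c_ny^2}+c_ny^2\theta^2+y\,h,\qquad c_n=\frac{2}{n+2}.
\end{equation}
Let $X$ be a compact manifold with boundary $M$. A metric $g$ on its interior is \emph{ACH with CR infinity $(H,J)$} if, in some collar with boundary defining function $\rho=y^{-1/2}$, the difference $g-g_{\theta,J}$ and all its covariant derivatives are $O(y^{-1/4})$. This is the definition of \cite{Bi}, with a particular rate of decay. We normalize the Einstein equation as
\[
 \Ein(g):=\Ric(g)+g=0,
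\]
which is convenient for taking products; the normalization of \cite{M1} is that of $c_ng$. An ACH-Einstein metric is \emph{nondegenerate} if the operator $L=\nabla^*\nabla-2\Ro$ on symmetric 2-tensors has no $L^2$ kernel. In this case all nearby structures $J$ are also CR infinities of Einstein metrics \cite{Bi}.

A CR infinity determines an \emph{almost contact structure}, that is, a reduction of the structure group of $TM$ to $U(n)$. Our main theorem says that this is the only condition on $M$.

\begin{thm}\label{thm:A}
Let $M$ be a closed connected almost contact manifold of dimension $2n+1\ge5$. Then there exists a nondegenerate ACH-Einstein manifold with boundary $M$ whose CR infinity lies in the given homotopy class of almost contact structures.
\end{thm}

The theorem applies, for example, to all tori and all homotopy spheres of odd dimension at least five, and to all closed connected spin$^c$ 5-manifolds. Only the homotopy class of the CR infinity is prescribed. We make no claim about a given contact or CR structure in this class.

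Under a connectivity assumption the filling can be prescribed as well.

\begin{thm}\label{thm:B}
Let $X$ be a compact connected almost complex manifold of dimension $2n+2\ge6$ such that $(X,\partial X)$ is $2$-connected. Then $X$ carries a nondegenerate ACH-Einstein metric whose CR infinity is homotopic to the almost contact structure induced on $\partial X$.
\end{thm}

The hypothesis allows handles of every index up to $2n-1$, whereas Stein domains have handles of index at most $n+1$. In the next result the CR infinity itself is prescribed, and it need not be close to any integrable structure.

\begin{thm}\label{thm:C}
Let $(Z,\omega,J)$ be a closed almost K\"ahler manifold with $[\omega]/2\pi$ integral. For every sufficiently large integer $m$ the following holds. If $\theta$ is a connection form on a circle bundle over $Z$ with $d\theta=m\omega$, then the associated disc bundle carries a nondegenerate ACH-Einstein metric whose CR infinity is the lift of $J$ to $\ker\theta$.
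\end{thm}

The proofs use metrics of Calabi type \cite{Ca} on disc bundles whose base varies slowly. As in Donaldson's work \cite{D}, a symplectic manifold looks flat once its form is multiplied by a large number, and this leads to Theorem \ref{thm:C}. We then show that such a disc bundle can be attached to a nondegenerate ACH-Einstein manifold along any codimension-two contact submanifold of the boundary with trivial normal bundle. If the submanifold is overtwisted, the base may have almost any topology, by the $h$-principles of \cite{BEM,CPP,EM}. This gives Theorem \ref{thm:B}.

Handles of index $2n$ cannot be obtained in this way, because of Stokes' theorem, and they are needed to reach arbitrary manifolds that are not simply connected. We build a substitute for them out of iterated twisted products of a four-dimensional piece with hyperbolic surfaces. A bordism argument then proves Theorem \ref{thm:A}.

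Several ingredients have precedents. The gluing scheme follows Mazzeo--Pacard \cite{MP} and \cite{BR}. Slowly varying necks are used for the Yamabe invariant in \cite{ADH}, and Calabi metrics serve as gluing models in K\"ahler geometry in \cite{FHJ,GH}. Symplectic handles attached along codimension-two contact submanifolds appear in \cite{E,DGZ}; see also \cite{CE,La} for flexible constructions of caps. The contact forms on our products are of the kind introduced by Bourgeois \cite{Bo} and Lerman \cite{Le}. The four-dimensional piece adapts a construction of Goldman, Kapovich and Leeb \cite{GKL}, and the use of bordism is modeled on \cite{BCS}.

In \S\ref{sec:pert} we reduce the gluing problems to Liouville theorems on limit spaces. The limit spaces are described in \S\ref{sec:models}, and the Liouville theorems are proved in \S\ref{sec:liouville}, together with Theorem \ref{thm:C}. Surgery along contact submanifolds is carried out in \S\ref{sec:surgery}, and the twisted products are constructed in \S\ref{sec:products}. Theorems \ref{thm:A} and \ref{thm:B} are proved in \S\ref{sec:topology}.

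Throughout, estimates written with $O$ or $o$ hold for derivatives as well. They are uniform in the index $j$ of a sequence unless we write $O_j$, and $o(1)$ refers to $j\to\infty$. We write $\Delta=-\nabla^*\nabla$ on functions, and $\Ro g=\Ric$. The letter $\chi$ denotes a fixed nonincreasing smooth function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $|\chi^{(m)}|\le C_{m,\epsilon}\chi^{1-\epsilon}$ for all $m$ and $0<\epsilon<1$.

\section{A perturbation theorem}\label{sec:pert}

For a positive function $w$, let $C^{k,\alpha}_w$ be the space of symmetric 2-tensors for which $\sup_xw(x)^{-1}\|\exp_x^*\sigma\|_{C^{k,\alpha}}$ is finite, the norm being taken on a ball of fixed small radius in the tangent space at $x$. We use the following result \cite[Proposition I.3.5 and Lemme I.4.3]{Bi}; see also \cite[\S1]{M2}.

\begin{thm}[Biquard]\label{thm:fredholm}
Let $g$ be an ACH metric in dimension $2n+2\ge4$, and let $w$ be comparable to $y^{-s}$ near the boundary, where $0<s<n+1$. Then $L\colon C^{2,\alpha}_w\to C^{0,\alpha}_w$ is Fredholm of index zero, and its kernel is the $L^2$ kernel.
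\end{thm}

Let $(Y,g)$ be a complete Einstein manifold with a positive function $w$. We say that $(Y,w)$ is \emph{Liouville} if every solution of $L\sigma=0$ with $|\sigma|\le Cw$ vanishes. We call $(Y,w)$ a \emph{limit} of a sequence $(X_j,g_j,w_j)$ at points $x_j\in X_j$ if there are local diffeomorphisms $\Phi_j$ into $X_j$, defined on neighborhoods of a point $o$ that exhaust $Y$, such that
\[
 \Phi_j(o)=x_j,\qquad \Phi_j^*g_j\to g\ \text{ in }C^\infty_{\mathrm{loc}},\qquad
 \Phi_j^*w_j/w_j(x_j)\to w\ \text{ in }C^0_{\mathrm{loc}}.
\]
The maps need not be injective, so a covering of a limit is again a limit.

\begin{dfn}
A sequence of ACH manifolds $(X_j,g_j)$ with weights $w_j$ is \emph{admissible} if the following conditions hold:
\begin{enumerate}
\item $0<w_j\le1$, and $w_j$ is comparable to $y^{-1/4}$ near $\partial X_j$, with constants that may depend on $j$;
\item $|\Ein(g_j)|+|\nabla\Ein(g_j)|\le\epsilon_jw_j$, where $\epsilon_j\to0$;
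\item every sequence of points $x_j\in X_j$, defined for infinitely many $j$, has a subsequence at which there is a Liouville limit.
\end{enumerate}
\end{dfn}

\begin{prop}\label{prop:pert}
If the sequence is admissible, then for large $j$ there is a nondegenerate ACH-Einstein metric on $X_j$ with the same CR infinity as $g_j$.
\end{prop}

\begin{proof}
By (3), for large $j$ the curvature of $g_j$, any fixed number of its derivatives, and the oscillation of $\log w_j$ on unit balls are uniformly bounded. So the Schauder estimates are uniform. We claim that
\begin{equation}\label{eq:apriori}
 \|\sigma\|_{C^{2,\alpha}_{w_j}}\le C\|L_{g_j}\sigma\|_{C^{0,\alpha}_{w_j}}
\end{equation}
for large $j$. Otherwise, along a subsequence, there are $\sigma_j$ with $\sup|\sigma_j|/w_j=1$ for which the right-hand norm tends to zero. Choose $x_j$ with $|\sigma_j(x_j)|\ge w_j(x_j)/2$ and pass to a Liouville limit. A subsequence of $\Phi_j^*\sigma_j/w_j(x_j)$ converges to a nonzero solution of $L\sigma=0$ with $|\sigma|\le w$, a contradiction.

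By \eqref{eq:apriori} and Theorem \ref{thm:fredholm}, $L_{g_j}$ has a uniformly bounded inverse. Consider the equation
\[
 \Ein(g_j+\sigma)+\delta^*_{g_j+\sigma}\beta=0,\qquad
 \beta=\delta_{g_j}\sigma+\tfrac12d\tr_{g_j}\sigma.
\]
Its linearization at $0$ differs from $\frac12L_{g_j}$ by an algebraic action of $\Ein(g_j)$. The nonlinear remainder satisfies a uniform quadratic estimate because $w_j\le1$. The contraction principle gives a solution of norm at most $C\epsilon_j$, and elliptic regularity gives the decay of its higher derivatives.

By the Bianchi identity, $(\nabla^*\nabla-\Ric)\beta=0$ for the metric $g_j+\sigma$. Its Ricci curvature is negative and $\beta$ tends to zero at infinity, so $\beta=0$ and $g_j+\sigma$ is Einstein. It is nondegenerate because \eqref{eq:apriori} survives a small perturbation.
\end{proof}

\begin{rem}\label{rem:frames}
We shall verify (2) and (3) by means of orthonormal coframes. If $de^I=\sum c^I_{JK}e^J\wedge e^K$, then the curvature and its covariant derivatives are universal polynomials in the structure functions $c^I_{JK}$ and their derivatives along the frame. Suppose that these functions differ by $O(\eta)$ from the bounded ones of an Einstein model. Then $\Ein=O(\eta)$. If $\eta\to0$, integration of the structure equations along rays exhibits the simply connected model as a limit.

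For example, when $M$ is the Heisenberg group and $0<y<\infty$, the metric \eqref{eq:model} is the complex hyperbolic space $\CH^{n+1}$ in horospherical coordinates. Hence $\Ein(g_{\theta,J})=O(y^{-1/2})$ in general, and $\CH^{n+1}$ is the limit as $y\to\infty$.

Note also that \eqref{eq:model} changes only by $O(y^{-1/2})$ under each of the following operations: replacing $(\theta,y)$ by $(f\theta,y/f)$; extending $h$ by means of another transversal; changing the collar so that $y$ moves by $O(1)$ and the point of $M$ moves by $O(1/y)$ along $H$. Collars related in these ways can be patched together.
\end{rem}

\section{K\"ahler models}\label{sec:models}

Let $(Z,\omega,J)$ be a $2n$-dimensional almost K\"ahler manifold. Suppose that its metric is a sum $\sum\gamma_i$, according to an orthogonal splitting of $TZ$ into complex subbundles of ranks $n_i$, and let $\kappa_i\ge0$ be functions on $Z$. Let $\theta$ be a connection form of period $2\pi$ on a circle bundle, with $d\theta=\omega$. The \emph{Calabi metric} of these data is
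\begin{equation}\label{eq:calabi}
 g=\frac{dy^2}{\phi}+\phi\,\theta^2+\sum_i(y+\kappa_i)\gamma_i,\qquad y\ge1,
\end{equation}
where
\[
 Q(y)=\prod_i(y+\kappa_i)^{n_i},\qquad \phi=\frac2Q\int_1^ysQ(s)\,ds.
\]
Since $\phi(1)=0$ and $\phi'(1)=2$, it is smooth on the associated disc bundle, with zero section $\{y=1\}$. Moreover $g=g_{\theta,J}+O(1/y)$.

We speak of \emph{Einstein data} if the $\kappa_i$ are constant and $Z$ is a product of complete K\"ahler manifolds of constant holomorphic sectional curvature with $\Ric(\gamma_i)=-\kappa_i\gamma_i$. Then $g$ is K\"ahler \cite{Ca}, with K\"ahler form and Ricci form
\[
 d(y\theta)+\sum\kappa_i\omega_i\qquad\text{and}\qquad
 -d\Big(\frac{(Q\phi)'}{2Q}\,\theta\Big)-\sum\kappa_i\omega_i.
\]
Hence $\Ein(g)=0$. Unless otherwise stated, the weight on any model is $y^{-1/4}$.

\begin{lem}\label{lem:slow}
Consider a sequence of data that subconverges smoothly to Einstein data at every sequence of base points. Then the Calabi metrics satisfy $\Ein=o(1)\,y^{-1/2}$. At points with $y$ bounded they subconverge to a Calabi metric of the limiting data, and at points with $y\to\infty$ they converge to $\CH^{n+1}$.
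\end{lem}

\begin{proof}
For bounded $y$ this is clear. For $y\ge2$ use the coframe consisting of $dy/\sqrt\phi$, $\sqrt\phi\,\theta$, and $\sqrt{y+\kappa_i}$ times unitary coframes for $\gamma_i$. Compare with the Einstein data whose constants are the values of $\kappa_i$ at the given point. The structure functions of the base and the derivatives of $\kappa_i$ differ from those of these data by $o(1)$, and they enter the structure functions of $g$ with coefficients $O(y^{-1/2})$. Now apply Remark \ref{rem:frames}.
\end{proof}

A \emph{flat region of radius $R$} in a weighted ACH manifold is an open set identified with the Calabi metric over the Euclidean ball of radius $R$ in $\bbC^n$, with $\kappa=0$. The identification is required to respect $\theta$, $y$, the collar and the weight.

We need one more model. Let $\bbH^2$ be the hyperbolic plane of curvature $-1$, and let $k\ge1$. Take $Z=\bbC^k\times\bbH^2$, replace the circle by a line, and replace the lower limit of integration by $0$. We obtain a complete K\"ahler--Einstein manifold $\bbW_k$, with $0<y<\infty$ and
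\begin{equation}\label{eq:wall}
 g=\frac{dy^2}\phi+\phi\,\theta^2+y|dz|^2+(1+y)g_{\bbH^2},\qquad
 \phi=y^2\,\frac{c_k+c_{k+1}y}{1+y}.
\end{equation}
It tends to $\CH^{k+2}$ as $y\to\infty$. The area form of $\bbH^2$ has a primitive that is bounded with all derivatives, and we use it in $\theta$. Then \eqref{eq:wall} differs from $\CH^{k+1}\times\bbH^2$ by $O(y)$ as $y\to0$.

The curvature of these K\"ahler metrics is read off from the coframe above. Put $b_i=1/(y+\kappa_i)$. If all $n_i=1$, the tangent space is the sum of the fiber direction $T_0$ and horizontal lines $T_1,\dots,T_n$. The only nonzero components are the bisectional curvatures $-P_{ab}$ of these lines, where, for distinct $i,j\ge1$,
\begin{equation}\label{eq:curv}
 P_{00}=\tfrac12\phi'',\quad P_{0i}=\tfrac12(\phi b_i)',\quad
 P_{ii}=\kappa_ib_i+\phi b_i^2,\quad P_{ij}=\tfrac12\phi b_ib_j.
\end{equation}
The Einstein equation reads $\sum_bP_{ab}=1$. On the symmetric product of $T_a^*$ and $T_b^*$, the operator $\Ro$ acts as $\Ro_{aa}=P_{aa}$ if $a=b$ and as $\Ro_{ab}=2P_{ab}$ otherwise. If instead $Z$ has a single factor, then $P_{00}$ and $P_{0i}$ are given by the same formulae, and the horizontal part of the curvature tensor is that of constant holomorphic sectional curvature $-\frac{2\kappa}{n+1}b-\phi b^2$.

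Finally we recall Koiso's identities \cite{Ko} on a K\"ahler manifold with $\Ric=-g$. The operator $L$ preserves hermitian and anti-hermitian tensors. On the former it is the Hodge Laplacian plus $2$. If $\sigma$ is a compactly supported symmetric $(2,0)$-tensor, and $\alpha$ is its conjugate regarded as a $T^{1,0}$-valued $(0,1)$-form, then
\begin{equation}\label{eq:koiso}
 \langle L\sigma,\sigma\rangle=2\|\bar\partial\alpha\|^2+2\|\bar\partial^*\alpha\|^2
 =2\|\nabla^{0,1}\sigma\|^2+2\langle\sigma-\Ro\sigma,\sigma\rangle.
\end{equation}
In particular $L\ge0$.

\section{Liouville theorems}\label{sec:liouville}

In this section $K$ denotes a complete K\"ahler manifold with $\Ric=-g$, bounded geometry and uniformly polynomial volume growth. It may be a point. We call $(Y,w)$ \emph{stably Liouville} if $(Y\times K,w)$ is Liouville for every such $K$.

On a product, symmetric 2-tensors split into three summands. On each of them $L=A+A'$, with $A$ acting on the first factor and $A'$ on the second, and $(A,A')$ is one of
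\begin{equation}\label{eq:split}
 (L,\nabla^*\nabla),\qquad(\nabla^*\nabla,\nabla^*\nabla),\qquad(\nabla^*\nabla,L).
\end{equation}
Thus $A'\ge0$ for K\"ahler--Einstein factors.

We use two standard facts about a function $\varphi$ whose logarithm is Lipschitz. If $L\sigma=0$ and $\varphi\sigma\in L^2$, then Agmon's identity holds:
\begin{equation}\label{eq:agmon}
 \langle L(\varphi\sigma),\varphi\sigma\rangle=\int|d\log\varphi|^2|\varphi\sigma|^2.
\end{equation}
If an operator $A$ as above satisfies $A\ge\lambda$, and $|d\log\varphi|\le\mu$, then
\begin{equation}\label{eq:davies}
 \|\varphi e^{-tA}\sigma\|\le e^{(\mu^2-\lambda)t}\|\varphi\sigma\|.
\end{equation}

On $\CH^{n+1}$ write $\theta=dv+\frac12\operatorname{Im}\bar z\cdot dz$ and $\zeta=y^{-1}+\frac14c_n|z|^2+ic_nv$. Let $d$ be $\sqrt{c_n}$ times the distance from the point $o$ with $(y,z,v)=(1/R,0,0)$. Then
\begin{equation}\label{eq:dist}
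 y|R+\zeta|^2=4R\cosh^2(d/2),\qquad \Delta y^{-s}=-c_ns(n+1-s)y^{-s},
\end{equation}
and large spheres have volume comparable to $e^{(n+1)d}$. Put $\lambda_n=c_n(n+1)^2/4$, so that $\lambda_n\ge2/3$ for $n\ge1$.

\begin{lem}\label{lem:heat}
Let $n\ge1$ and let $A$ be $L$ or $\nabla^*\nabla$ on $\CH^{n+1}$. Then $A\ge\lambda_n$. For each $s<n+1$ there is $\epsilon>0$ such that the heat kernel satisfies $|e^{-tA}(o,\cdot)|\le Ce^{-\epsilon t-sd}$ for $t\ge2$.
\end{lem}

\begin{proof}
The bound for $\nabla^*\nabla$ follows from \eqref{eq:dist} and Kato's inequality. It implies the bound for $L$ on hermitian tensors, where $\Ro\le0$.

On anti-hermitian tensors $\Ro=c_n$, so the last term of \eqref{eq:koiso} is $nc_n\|\sigma\|^2$. We improve this by the method of Donnelly and Fefferman \cite{DF}. The potential $\psi=(n+2)\log y$ satisfies $|d\psi|^2=4/c_n$, and $i\partial\bar\partial\psi$ is the K\"ahler form. Multiplying the metric of $T^{1,0}$ by $e^{a\psi}$ adds $2an$ to the curvature term of \eqref{eq:koiso}. Apply the resulting inequality to $e^{-a\psi/2}\alpha$. The triangle inequality gives
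\[
 \langle L\sigma,\sigma\rangle^{1/2}\ge\big(\sqrt{nc_n+2an}-a/\sqrt{c_n}\big)\|\sigma\|.
\]
The choice $a=c_n(n-1)/2$ yields $L\ge\lambda_n$.

By \eqref{eq:davies}, the $L^2$ norm of $e^{bd}e^{-tA}(o,\cdot)$ decays exponentially in $t$ whenever $0\le b<(n+1)/2$. The pointwise norm of the kernel is a radial function. Local parabolic estimates therefore give the assertion with $s=b+(n+1)/2$.
\end{proof}

\begin{prop}\label{prop:CH}
Let $n\ge1$.

(1) $\CH^{n+1}$ is stably Liouville for any finite sum of weights $y^{-a}$ with $0<a<n+1$. It is also stably Liouville for the weight $(1+yq)^{-1/4}$, where $q$ is the sum of the squares of two real affine functions of $z$ with independent differentials.

(2) $(\CH^{n+1}\times\bbH^2,y^{-1/4})$ is stably Liouville.
\end{prop}

\begin{proof}
(1) Each of these weights satisfies $\int we^{-sd}<\infty$ for $s$ close to $n+1$. Indeed, by \eqref{eq:dist}, integration in $(z,v)$ reduces the integral for $y^{-a}$ to
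\[
 \int_0^\infty y^{n-a-s}(1+1/y)^{n+1-2s}\,dy,
\]
which converges when $s>\max(a,n+1-a)$. The additional factor $q^{-1/4}$ is uniformly locally integrable and does not affect convergence.

Let $L\sigma=0$ and $|\sigma|\le w$. Since $\sigma$ grows at most exponentially, we have $\sigma=e^{-tA}e^{-tA'}\sigma$ on each summand. Put $\varphi=e^{-\mu\dist}$ on $K$, the distance being measured from a fixed point. By \eqref{eq:davies} and Lemma \ref{lem:heat},
\[
 \|\varphi\,\sigma(o,\cdot)\|_{L^2(K)}\le C_\mu e^{(\mu^2-\epsilon)t}\int we^{-sd}.
\]
Take $\mu^2<\epsilon$ and let $t\to\infty$. The same argument applies at every point $o$.

(2) Replace $K$ by $\bbH^2\times K$. There are square-integrable $\varphi$ on this space with $\sup|d\log\varphi|^2$ arbitrarily close to $1/4$. On the first summand of \eqref{eq:split} we have $A'\ge1/4$, so the preceding argument applies. On the other two, Kato's inequality and \eqref{eq:dist} show that $e^{-tA}$ multiplies the bound $y^{-1/4}$ by $e^{-\nu t}$, where
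\[
 \nu=\frac{4n+3}{8(n+2)}\ge\frac7{24}>\frac14.
\]
This beats the growth of $e^{-tA'}$ allowed by \eqref{eq:davies}.
\end{proof}

\begin{lem}\label{lem:decay}
Let $Y$ be a complete Einstein manifold with a positive function $y$, such that $(Y,y/y(x))$ converges to $(\CH^{n+1},y)$ at points $x$ with $y(x)\to\infty$. If $L\sigma=0$ on $Y\times K$ and $|\sigma|\le y^{-1/4}$, then $|\sigma|\le C_sy^{-s}$ on $\{y\ge1\}$ for every $s<n+1$.
\end{lem}

\begin{proof}
We may assume $s>1/4$. Let $C_i$ be the supremum of $|\sigma|/(y^{-s}+i^{-1}y^{-1/4})$ on $\{y\ge1\}$. If $C_i\to\infty$, then $y\to\infty$ at points where half of the supremum is attained. After normalization we obtain a nonzero solution on a product $\CH^{n+1}\times K'$ that is bounded by $y^{-s}+y^{-1/4}$. This contradicts Proposition \ref{prop:CH}.
\end{proof}

\begin{prop}\label{prop:spaceform}
Let $n\ge2$ and $0\le\kappa\le n+1$. The Calabi metric over the simply connected complex space form of dimension $n$ with $\Ric=-\kappa$ is Liouville.
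\end{prop}

\begin{proof}
Put $t=y+\kappa$. Then
\[
 \phi=(c_n-m)t^2-\frac{2\kappa}{n+1}\,t,\qquad
 m=\frac{2(n+1-\kappa)(1+\kappa)^{n+1}}{(n+1)(n+2)\,t^{n+2}}\ge0.
\]
The function $P=P_{0i}=\frac12(c_n+(n+1)m)$ is largest at $y=1$, where it equals $1/(1+\kappa)$. So $P\le1$.

On anti-hermitian tensors the eigenvalues of $\Ro$ are $c_n-\frac12n(n+1)m$, $c_n-m$ and $2P$. On hermitian tensors they are $-1$, $-P$, $\frac12(m-c_n)$ and $(n+1)P-1$. In each list the last one is the largest; denote it by $\Ro_{\max}$. We have
\[
 \Delta t^{-a}=-\big(2aP+a(n-a)\phi t^{-2}\big)t^{-a}.
\]
Hence $f=t^{-2}$ in the first case, and $f=t^{-n}$ in the second, satisfy $\Delta f+2\Ro_{\max}f\le0$.

Suppose that $\sigma$ is a nonzero solution of one of the two types, with $|\sigma|\le y^{-1/4}$. By Lemma \ref{lem:decay}, $|\sigma|/f$ tends to zero uniformly as $y\to\infty$. The level sets of $y$ are homogeneous, so after translating and passing to a limit we may assume that $|\sigma|/f$ attains its supremum. But $\Delta|\sigma|+2\Ro_{\max}|\sigma|\ge0$, and the strong maximum principle makes $|\sigma|/f$ a positive constant. This is a contradiction.
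\end{proof}

\begin{prop}\label{prop:poly}
Let $(Y,y)$ be as in Lemma \ref{lem:decay}, with $y\ge1$, $n\ge1$ and bounded geometry. Assume that $\{y\le T\}\cap B(o,t)$ has volume at most $CT^{n+1}(1+t)^C$, and that for each $T$ all points lie within bounded distance of $\{y\ge T\}$. If $Y$ is a complex hyperbolic surface, or a Calabi metric of Einstein data with all $n_i=1$, then it is stably Liouville.
\end{prop}

\begin{proof}
It suffices to show that $-\Delta$ and $L$ have positive lower bounds on $Y$. Indeed, $L$ then has one on $Y\times K$, and Lemma \ref{lem:decay} allows us to use \eqref{eq:agmon} with $\varphi=e^{-\mu\dist}$ for arbitrarily small $\mu$.

For large $y$, the function $\log y$ has bounded gradient and its Laplacian has a positive lower bound. This bounds $-\Delta$ from below there, and the local Poincar\'e inequality extends the bound to $Y$. For $L$ we only have to consider anti-hermitian tensors. In the complex hyperbolic case \eqref{eq:koiso} gives $L\ge2/3$.

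Consider a Calabi metric. Since $yQ$ is log-concave, $\phi<2y/(y^{-1}+\sum b_j)$. As $b_i\le1/y$, it follows that
\[
 P_{0i}=b_i\Big(y-\tfrac12\phi\big(b_i+\textstyle\sum_jb_j\big)\Big)>0,\qquad P_{ij}\le\tfrac13.
\]
Put $S=\sum_{i\ge1}P_{0i}=1-P_{00}$. In \eqref{eq:koiso} we keep only the derivative along the fibers. The lines $T_a$ are parallel along each fiber. Absorb the factor $Q$ of the volume form into the metric of $T_a^*\otimes T_b^*$, which makes its curvature along the fiber equal to $F_{ab}=P_{0a}+P_{0b}-S$. Then $L$ is bounded below by the following operators on the fiber:
\begin{equation}\label{eq:fiber}
 2(\nabla^{0,1})^*\nabla^{0,1}+2-2\Ro_{ab}=\nabla^*\nabla+U_{ab},\qquad
 U_{ab}=2-2\Ro_{ab}-F_{ab}.
\end{equation}
Their essential spectra are positive, because $2-2\Ro_{ab}\to nc_n$ at infinity. It remains to exclude eigenvalues $\le0$. We have
\begin{equation}\label{eq:three}
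 2-2\Ro_{00}=2S,\qquad U_{ii}=S+2\sum_{j\ne0,i}P_{ij},\qquad U_{ij}\ge2-4P_{ij}\ge\tfrac23,
\end{equation}
all of which are positive. Lastly $U_{0i}=1+2S-5P_{0i}$. Applying the scalar operator on the fiber to $b_i$, we find
\[
 \frac{-(\phi b_i')'+U_{0i}b_i}{b_i}=\kappa_ib_i+\sum_{j\ne0,i}(P_{ij}+2P_{0j})\ge0.
\]
By Kato's inequality the operator is nonnegative. A null vector would force $n=1$, $\kappa_1=0$, and equality in Kato's inequality, hence $F_{01}\equiv0$. But in that case $F_{01}=1-P_{01}$ tends to $2/3$.
\end{proof}

\begin{prop}\label{prop:wall}
The space $\bbW_k$ is stably Liouville for every $k\ge1$.
\end{prop}

\begin{proof}
From \eqref{eq:wall} we get $P_{00}\le c_k\le2/3$ and $P_{0i}\le c_k/2\le1/3$. Thus $S\ge1/3$ and $2-2\Ro_{0i}\ge2/3$. Formulae \eqref{eq:fiber} and \eqref{eq:three} remain valid and give $L\ge1/3$. Moreover $\Delta\log y=2-\phi/y^2\ge4/3$ and $|d\log y|^2\le2/3$, so $-\Delta\ge2/3$. Hence $L\ge1/3$ on $\bbW_k\times K$.

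For tensors supported where $y$ is small, comparison with $\CH^{k+1}\times\bbH^2\times K$ gives a lower bound arbitrarily close to $\lambda_k$. Use a quadratic partition of unity that varies slowly in $\log y$. For each $\epsilon>0$ we obtain $y_1>0$ such that
\begin{equation}\label{eq:ims}
 \langle L\tau,\tau\rangle\ge(\lambda_k-\epsilon)\int_{y\le y_1}|\tau|^2+(\tfrac13-\epsilon)\int_{y\ge y_1}|\tau|^2.
\end{equation}

Take $a$ slightly larger than $(k+1)/4$, and take $\varphi_0\in L^2(\bbH^2\times K)$ with $|d\log\varphi_0|^2\le\frac14+\epsilon$. With $\zeta$ the function of $(y,z,v)$ defined above for $\CH^{k+1}$, set
\[
 \varphi=\big(\min(y,y_1)\,|R+\zeta|^2\big)^{-a}\varphi_0.
\]
Let $L\sigma=0$ and $|\sigma|\le y^{-1/4}$. We claim that $\varphi\sigma\in L^2$. The integral over $(z,v)$ converges because $4a>k+1$. What remains is $O(y^{2a-3/2})\,dy$ as $y\to0$, and is integrable at infinity by Lemma \ref{lem:decay}.

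On $\{y\ge y_1\}$ the gradient of $\log|R+\zeta|$ tends to zero uniformly as $R\to\infty$. On $\{y\le y_1\}$, equation \eqref{eq:dist} bounds $|d\log\varphi|^2$ by a number as close as we wish to $c_ka^2+\frac14$, and so to $\frac14\lambda_k+\frac14$. Since $\frac14<\frac13$ and $\frac14\lambda_k+\frac14<\lambda_k$, formulae \eqref{eq:agmon} and \eqref{eq:ims} imply $\sigma=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
As $m\to\infty$, the data $(Z,m\omega,J)$ with $\kappa=0$ converge to $\bbC^n$ at all base points. By Lemma \ref{lem:slow} and Proposition \ref{prop:poly}, their Calabi metrics form an admissible sequence, for any choice of the bundles and connections. Apply Proposition \ref{prop:pert}.
\end{proof}

\section{Surgery along contact submanifolds}\label{sec:surgery}

Let $n\ge2$, and let $(X_0,g_0)$ be a nondegenerate ACH-Einstein manifold of dimension $2n+2$, not necessarily connected. Let $(B,\alpha)$ be a closed $(2n-1)$-dimensional contact manifold. Assume that $M=\partial X_0$ contains a tube $B\times D^2$ on which the contact structure is the kernel of
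\begin{equation}\label{eq:tube}
 \theta_0=\alpha+r^2d\vartheta.
\end{equation}
We shrink the disc as needed and write $M^\circ$ for the complement of the tube.

A \emph{Liouville cobordism} from $(B,\alpha)$ to $(B',\alpha')$ is a compact cobordism $V$ with a 1-form $\lambda$ restricting to $\alpha$ and $\alpha'$, such that $d\lambda$ is symplectic and the Liouville vector field points inward along $B$ and outward along $B'$.

\begin{prop}\label{prop:surgery}
(1) If $(V,\lambda)$ is such a cobordism, then $X_0\cup_{B\times D^2}(V\times D^2)$ carries a nondegenerate ACH-Einstein metric. Its contact structure at infinity is the original one on $M^\circ$, is $\ker(d\vartheta+m\lambda)$ on $V\times S^1$ for some large $m$, and is $\ker(\alpha'+r^2d\vartheta)$ on $B'\times D^2$.

(2) Suppose that $(B,\alpha)$ is a union of standard spheres. Let $X_i$ be an admissible sequence with flat regions whose radii tend to infinity. Let $N_i^\circ$ be $\partial X_i$ with the part over a ball in the flat region removed. For large $i$, the contact manifold obtained by gluing a copy of $N_i^\circ$ to each boundary component $S^{2n-1}\times S^1$ of $M^\circ$ bounds a nondegenerate ACH-Einstein manifold.
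\end{prop}

\begin{proof}
Extend $\theta_0$ to a contact form on $M$, denote the corresponding collar coordinate by $\hat y$, and write $g_0=g_{\theta_0,J}+\sigma_0$. Choose a compatible $J_B$ on $\ker\alpha$, with Levi form $h_B$; in case (2) take the standard one. Let $J_1$ be the structure on the tube with Levi form $h_B+2(dr^2+r^2d\vartheta^2)$. Introduce
\begin{equation}\label{eq:yp}
 y=1+\hat yr^2,\qquad p=\frac1{r^2+(n+2)/\hat y},\qquad\text{so that}\qquad\hat y=p\,(y+n+1).
\end{equation}
The sets on which $p$ is large are small neighborhoods of $B$ in $X_0$. Substitution gives
\begin{equation}\label{eq:identity}
 g_{\theta_0,J_1}=\frac{dy^2}\phi+\phi\,(d\vartheta+p\alpha)^2
 +(y+n+1)\Big(\frac{dp^2}{2p^2}+2p^2\alpha^2+p\,h_B\Big),
\end{equation}
where $\phi=c_n(y-1)(y+n+1)$. This is exactly a Calabi metric with $\kappa=n+1$ over the symplectization of $B$. We take $w=y^{-1/4}$ near $B$, and extend it over $X_0$ so that it is comparable to $\hat y^{-1/4}$ at the rest of the boundary. We now construct metrics $g_j$ in three steps.

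\emph{Step 1: changing $J$ near $B$.} The submanifold $B$ need not be compatible with $J$. Join $J_0=J$ to $J_1$ by a path $J_t$ of compatible structures on the tube. Keep $g_0$ where $\log p\le j-1$, and cut off $\sigma_0$ on $j-1\le\log p\le j$. On $j\le\log p\le3j$ use formula \eqref{eq:model} with $J_t$ in place of $J$, where $t=1-\chi(j^{-1}\log p)$.

By \eqref{eq:yp}, all derivatives of $\log p$ along an orthonormal frame of \eqref{eq:model} are $O(y^{-1/2})$. So on the modified region
\[
 \Ein(g_j)=O(\hat y^{-1/4})+O(j^{-1}y^{-1/2})=O(p^{-1/4}+j^{-1})\,w=o(1)\,w.
\]

\emph{Step 2: flattening the base.} For $\log p\ge3j$ use the Calabi metric with $\theta=d\vartheta+p\alpha$ and
\begin{equation}\label{eq:neck}
 \gamma=\frac{dp^2}{2b^2p^2}+2b^2p^2\alpha^2+p\,h_B,\qquad
 b=\beta+(1-\beta)p^{-1/2},\qquad\kappa=(n+1)\beta^2,
\end{equation}
where $\beta=\chi(j^{-1}\log p-2)$. Let $e^0=dp/(\sqrt2\,bp)$ and $e^1=\sqrt2\,bp\,\alpha$, and let $e^a$ be $\sqrt p$ times a unitary coframe of $h_B$. Then
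\begin{align*}
 de^1&=\sqrt2\,(b+p\partial_pb)\,e^0\wedge e^1+\sqrt2\,b\,(p\,d\alpha),\\
 de^a&=\tfrac1{\sqrt2}\,b\,e^0\wedge e^a+O(p^{-1/2}),
\end{align*}
and $p\partial_pb=o(1)$. For constant $b$, and without the error term, these are the structure equations of the complex space form with $\Ric=-(n+1)b^2$. Hence Lemma \ref{lem:slow} applies. For $\log p\ge4j$ we have $\kappa=0$, and $\gamma$ is the cone metric $dp^2/2p+p(2\alpha^2+h_B)$.

\emph{Step 3: closing the cone.} In case (2) the cone is $\bbC^n$, with $p=|z|^2/2$. For $i$ large in terms of $j$, we continue it by the complement in $X_i$ of the part over $\{p\le e^{5j}\}$, with the metric and the weight of $X_i$.

In case (1), choose a compatible almost complex structure on $V$ whose metric is conical near both ends, and put $m=e^{5j}$. At $p=m$ we attach $(V,m\lambda)$, and use the Calabi metric with $\theta=d\vartheta+m\lambda$ and $\kappa=0$. This base converges to $\bbC^n$. Beyond $B'$ we attach the part $\{p\ge m\}$ of its symplectization, with the data \eqref{eq:neck} for $B'$ and $\beta=1-\chi(j^{-1}\log(p/m))$. Lemma \ref{lem:slow} applies again.

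For large $p$, the identity \eqref{eq:identity}, read backward, compactifies this end by adding $B'$. On this end we use the weight $(y+\hat y/p')^{-1/4}$, where $p'=me^{3j}$, patched with $y^{-1/4}$ where $p$ is near $m$. It is comparable to $y^{-1/4}$ for $p\le p'$. For $p\ge p'$ it is comparable to $(\hat y/p')^{-1/4}$, while $\Ein(g_j)=O(\hat y^{-1/2})$.

In both cases $g_j$ is ACH by Remark \ref{rem:frames}, and the first two conditions of admissibility hold. Apart from those of $X_i$, the limits are:
\begin{itemize}
\item the spaces of Proposition \ref{prop:spaceform};
\item $\CH^{n+1}$, with a weight dominated by one of those in Proposition \ref{prop:CH} (1);
\item $(X_0,w)$.
\end{itemize}
To see that the last one is Liouville, let $L\sigma=0$ and $|\sigma|\le w$. Take $n+\frac34<s<n+1$. By Theorem \ref{thm:fredholm}, every compactly supported smooth $\tau$ is of the form $L\tau'$ with $\tau'=O(\hat y^{-s})$. Near $B$ we have $w\le\hat y^{-1/4}r^{-1/2}$, so $w\hat y^{-s}$ is integrable on $X_0$. We may therefore integrate by parts, and $\langle\sigma,\tau\rangle=0$. Proposition \ref{prop:pert} finishes the proof.
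\end{proof}

\section{Twisted products with surfaces}\label{sec:products}

In the circle bundles of Theorem \ref{thm:C} the fiber is a torsion class in homology. We now construct examples in which it has infinite order.

\begin{prop}\label{prop:essential}
For each $n\ge1$ there is an admissible sequence $X_j$ of dimension $2n+2$, with connected boundaries $N_j$, such that $X_j$ has a flat region of radius tending to infinity, and $N_j$ admits a map to $S^1$ of degree one on the circle fibers of this region.
\end{prop}

We construct such sequences in dimension $2k+2$ for $k=1,\dots,n$ in turn. We require in addition that
\begin{itemize}
\item[$(*)$] $w_j=y^{-1/4}$ for a smooth extension $y\ge1$ of the collar coordinate, $g_j-g_{\theta,J}=O_j(y^{-1/2})$, and the limits can be chosen stably Liouville.
\end{itemize}

Fix a closed hyperbolic surface $\Sigma_0$ that is divided by a very short geodesic into a one-holed torus and a subsurface $\Pi$ of genus $2n(n+1)$. Collapsing $\Pi$ gives a smooth map $\Sigma_0\to\bbR^2/\bbZ^2$. Let $\hat\Sigma$ be the induced $\bbZ^2$-cover, and let $x\colon\hat\Sigma\to\bbR^2$ be the lifted map. The surface $\hat\Sigma$ has polynomial growth. For a large integer $\Lambda$, put $\Sigma=\hat\Sigma/\Lambda\bbZ^2$, with metric $g_\Sigma$ and area form $\omega_\Sigma$. We write $|x|$ for the distance from $0$ in $\bbR^2/\Lambda\bbZ^2$.

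\begin{lem}\label{lem:start}
The required sequence exists for $k=1$.
\end{lem}

\begin{proof}
Let $r$ be large and $\Lambda\ge10r^2$. Let $D_\bbC$ be $\Sigma$ minus one copy of $\Pi$, located near $|x|=\Lambda/2$. Over $D_\bbC$ we take the Calabi metric with
\[
 \gamma=\ell g_\Sigma,\qquad\kappa=1/\ell,\qquad\ell=\tfrac12+r\chi(|x|/r^2).
\]
We choose $r$ so that $e=\frac1{2\pi}\int_{D_\bbC}\ell\,\omega_\Sigma$ is an integer. The connection can then be chosen with trivial holonomy along the boundary. Since $d\log\ell=O(1/r)$, Lemma \ref{lem:slow} applies as $r\to\infty$. Where $\ell=1/2$ the metric is complex hyperbolic.

Next let $D_\bbR$ be an oriented surface with one geodesic boundary component, of the same curvature as a totally real plane in $\CH^2$. We build it from a chain of identical two-holed tori, closed off by a one-holed torus. Its boundary is given the length of $\partial D_\bbC$ in the zero section. The normal bundle of the totally real plane induces a complex hyperbolic metric on a disc bundle over $D_\bbR$.

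We join the two bundles as in \cite{GKL}. Let $Y_0$ be the quotient of $\CH^2$ by a pure translation of this length. Its closed geodesic lies in a complex and in a totally real cylinder, both totally geodesic. In each cylinder take the points at distance more than $T$ on one side of the geodesic, and take their preimage under the orthogonal projection onto that cylinder. The two preimages shrink to disjoint curves at infinity as $T\to\infty$. So they have disjoint closures for some $T$ independent of the length. By the collar lemma, the boundaries of $D_\bbC$ and $D_\bbR$ have collars of width more than $T+1$, provided the geodesic in $\Sigma_0$ was short enough. We can therefore replace the two preimages by the corresponding parts of our disc bundles, gluing by holomorphic isometries. Call the result $X$.

Over $D_\bbR$, take $\log y$ to be $\sqrt{c_1}$ times the distance from the zero section, when this distance is large. The remaining piece of $Y_0$ is independent of the parameters. On it we interpolate between the two contact forms and use the geodesic collar of \cite[\S1]{M1}. Thus $X$ is ACH and satisfies the first two conditions of $(*)$. Its limits are $\CH^2$, Calabi metrics over $\hat\Sigma$ or $\bbC$, and complex hyperbolic surfaces assembled in the same way from periodic pieces. The cores of the latter have polynomial growth. All are stably Liouville by Propositions \ref{prop:CH} and \ref{prop:poly}. This holds however the genus of $D_\bbR$ varies along the sequence.

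The manifold $X$ retracts onto the closed surface $D=D_\bbC\cup D_\bbR$, so $N=\partial X$ is connected. The normal bundle of a Lagrangian surface is its cotangent bundle, whence
\[
 D\cdot D=2\operatorname{genus}(D_\bbR)-e+\mathrm{const}.
\]
Choose the parity of $e$, and then the genus, so that $D\cdot D=0$. The Poincar\'e dual of $D$ in $H^2(X,N;\bbZ)$ then vanishes in $H^2(X;\bbZ)$, so it is the coboundary of a class in $H^1(N;\bbZ)$. This class takes the value $\pm1$ on a circle fiber, because the disc fiber meets $D$ once.
\end{proof}

The inductive step needs two preparations. On a contact manifold $(N,\theta)$, let $X_f$ be the contact vector field with $\theta(X_f)=f$, and define $\{f,f'\}$ by $[X_f,X_{f'}]=X_{\{f,f'\}}$.

\begin{lem}\label{lem:brackets}
If $N$ is closed and of dimension $2k+1$, then $1=\sum_\nu\{f_\nu,f_\nu'\}$ with at most $(2k+2)(k+2)$ terms.
\end{lem}

\begin{proof}
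In a chart where $\theta=dv-\sum t_i\,ds_i$, every compactly supported function $G$ satisfies
\[
 (k+2)G=\{1,(v-s\cdot t)G\}+\sum_i\{s_i,t_iG\}+\{G,v\}.
\]
The functions $1$, $s_i$, $v$ may be cut off away from the support of $G$. Cover $N$ by $2k+2$ sets, each a disjoint union of such charts, and use a partition of unity.
\end{proof}

Let $r\ge2$. For $1/\Lambda\le u\le1$ define the following functions on $\Sigma$:
\[
 \ell_u=\frac{r^3}{\Lambda^2}+r^3a(u)\,\frac{u^2\chi(10|x|/\Lambda)}{(1+u^2|x|^2)^2},\qquad q=\frac u{1+u|x|}.
\]
Here $a(u)$ is chosen so that the second term of $\ell_u$ has integral $r^3$. The function $\log a$ is bounded together with its derivatives by $u\partial_u$. With constants independent of $r$, $u$ and $\Lambda$, we have
\begin{equation}\label{eq:ell}
 \ell_u\le Cr^3u^2,\qquad q\le Cu^{1/2}\ell_u^{1/4},\qquad
 |(u\partial_u)^l\nabla^m\ell_u|\le Cq^{\min(m,1)}\ell_u.
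\end{equation}
Call a copy of $\Pi$ \emph{outer} if $|x|\ge\Lambda/4$ on it. Fix a 2-form $\Omega_\Pi$ of integral one with compact support in the interior of $\Pi$. Let $\tau$ be $\int\ell_u\omega_\Sigma$ divided by the number of outer copies. It is independent of $u$ and comparable to $r^3\Lambda^{-2}$.

\begin{lem}\label{lem:primitive}
There are 1-forms $\lambda_u$ on $\Sigma$ such that
\[
 d\lambda_u=\ell_u\omega_\Sigma-\tau\sum_{\mathrm{outer}}\Omega_\Pi,\qquad
 |(u\partial_u)^l\nabla^m\lambda_u|\le Cr^3q.
\]
On the outer copies of $\Pi$ the bound improves to $Cr^3\Lambda^{-2}$.
\end{lem}

\begin{proof}
Decompose the right-hand side by a periodic partition of unity indexed by $p\in(\bbZ/\Lambda)^2$, and let $m_p$ be the integrals of the pieces. They sum to zero, and
\[
 |m_p|\le Cr^3\big(\Lambda^{-2}+u^2(1+u|p|)^{-4}\big).
\]
The gradient of the Green function of the discrete torus is bounded by $C/(1+|p|)$. Hence there is a flow along the edges with divergence $m_p$ and size at most $Cr^3q$. Realize it by multiples of the translates of two fixed 1-forms, supported in strips that join neighboring cells and avoid the copies of $\Pi$.

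What is left is a sum of 2-forms of integral zero, which obey the same bound as $m_p$. Each is supported in a translate of a fixed bounded connected open set, and we apply to it a fixed right inverse of $d$ with compact supports. The construction is linear, so it commutes with $u\partial_u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:essential}]
Suppose that the sequence has been constructed for some $k<n$. Let $(X,g)$ be its $j$th member, with boundary $(N,\theta)$ and a flat region of radius $4R$. Choose $r=r_j\to\infty$ with $r^3/R\to0$. The integer $\Lambda$ will be chosen last, large in terms of $j$. We construct a metric on $X\times\Sigma$.

\emph{The contact form.} Define $u=\Lambda^{-1}+r^{-1}\chi(2|z|/R)$ over the flat region, and $u=\Lambda^{-1}$ on the rest of $N$. It is invariant under the Reeb flow, so any two functions of $u$ have zero bracket. Regard $\lambda_u$ as a 1-form on $\Sigma$ with values in functions on $N$.

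Take $f_\nu$, $f'_\nu$ from Lemma \ref{lem:brackets}. In disjoint one-holed tori inside $\Pi$ choose compactly supported closed 1-forms $\eta_\nu$, $\eta_\nu'$ with $\int\eta_\nu\wedge\eta_\nu'=-1$. Choose $\mu_\nu$, compactly supported in the interior of $\Pi$, with $d\mu_\nu=\Omega_\Pi+\eta_\nu\wedge\eta_\nu'$. Define a 1-form on $\Sigma$ with values in contact vector fields by
\[
 \caA=X_{\lambda_u}+\sum_{\mathrm{outer}}\sum_\nu
 \Big(\sqrt\tau\,(X_{f_\nu}\eta_\nu+X_{f'_\nu}\eta'_\nu)+\tau X_{\{f_\nu,f'_\nu\}}\mu_\nu\Big).
\]
In the curvature $\caF=d\caA-\frac12[\caA\wedge\caA]$, each outer copy contributes $\tau X_1\Omega_\Pi+O_j(\Lambda^{-3})$. This cancels the corresponding term of $d\lambda_u$. Thus
\[
 \caF=X_\ell\,\omega_\Sigma,\qquad\ell=\ell_u+O_j(\Lambda^{-3})>0,
\]
where the error is supported over the outer copies.

For a covariant tensor $\beta$ on $N$, let $\beta^\caA$ be its pullback by $\mathrm{id}+\caA\colon TN\oplus T\Sigma\to TN$. Let $\varsigma^i$ be an orthonormal coframe of $\Sigma$ and write $\caA=\sum\caA_i\varsigma^i$. For a 1-form $\beta$ we have
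\begin{equation}\label{eq:twist}
 d(\beta^\caA)=(d\beta)^\caA+\beta(\caF)-\sum_i\varsigma^i\wedge(\mathcal L_{\caA_i}\beta)^\caA.
\end{equation}
Hence $\theta'=\theta^\caA$ is a contact form on $N\times\Sigma$, and $h^\caA+\ell g_\Sigma$ restricts to the Levi form of a compatible structure $J'$.

\emph{The metric.} Let $U$ be the part of the flat region over $\{|z|\le3R\}$. Extend the vector fields to the collar independently of $y$. Those generated by compactly supported functions of $z$ extend naturally over the flat region. For the Reeb field and the finitely many remaining fields, fix extensions to $X$, the Reeb field being the fiber rotation on $U$.

Using fixed cutoffs, extend $\ell$ to a nonnegative function on $X\times\Sigma$ supported over the union of the collar and the flat region. We take it independent of $y$ for large $y$, equal to $\ell_u+O_j(\Lambda^{-3})$ on $U$, and $O_j(\Lambda^{-2})$ elsewhere. Put
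\[
 \phi_\ell=\frac2{y^k(1+\ell y)}\int_1^ys^{k+1}(1+\ell s)\,ds,
\]
and
\[
 g'=\Big(g+(\phi_\ell^{-1}-\phi_0^{-1})\,dy^2+(\phi_\ell-\phi_0)\,\theta^2\Big)^\caA+(1+\ell y)g_\Sigma.
\]
This is smooth, because $\phi_\ell-\phi_0$ vanishes to second order at $y=1$, and it equals $g_{\theta',J'}+O_j(y^{-1/2})$. We keep the weight $y^{-1/4}$.

\emph{The error.} On the collar, $g$ differs from $dy^2/\phi_0+\phi_0\theta^2+yh$ by $O_j(y^{-1/2})$. Let $\theta^a$ be local unitary coframes of $h$, taken to be the Euclidean one on the flat region. Their exterior derivatives contribute $O_j(y^{-1/2})$ to the structure functions. Both errors vanish on $U$. Choose $y_j\to\infty$, independent of $\Lambda$ and beyond the cutoffs, so that they are $o(1)\,y^{-1/4}$ for $y\ge y_j$.

On $U\cup\{y\ge y_j\}$ we compare $g'$ with the Calabi metric over $\bbC^k\times(\Sigma,\ell g_\Sigma)$, where $\ell$ is frozen at its value at the given point and $\kappa=(0,1/\ell)$. For $y\ge2$ we use the coframe
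\[
 dy/\sqrt{\phi_\ell},\qquad\sqrt{\phi_\ell}\,\theta',\qquad
 \sqrt y\,(\theta^a)^\caA,\qquad\sqrt{1+\ell y}\,\varsigma^i.
\]
The $m$th derivatives of $\log\phi_\ell$ and $\log(1+\ell y)$ with respect to $\ell$ are $O\big((y/(1+\ell y))^m\big)$. By the choice of $\chi$, taking any positive number of derivatives along $N$ multiplies the bounds for $\ell_u$ and $\lambda_u$ by $CR^{-1}u^{-1/10}$. By \eqref{eq:twist} there are three further kinds of error in the structure functions. We estimate them using \eqref{eq:ell}, Lemma \ref{lem:primitive}, and the inequality $\ell^{1/4}(1+\ell y)^{-1/2}\le y^{-1/4}$.

First, the derivatives of $\ell_u$ along $N$, including the terms $\theta^a(\caF)$, contribute at most
\[
 C\frac{\ell y}{1+\ell y}\,y^{-1/2}R^{-1}u^{-1/10}
 \le C(r^3u^2y)^{1/20}y^{-1/2}R^{-1}u^{-1/10}\le C\frac{r^3}R\,y^{-1/4}.
\]
Second, the derivatives of $\ell_u$ along $\Sigma$ contribute at most
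\[
 Cq\,(1+\ell y)^{-1/2}\le Cu^{1/2}y^{-1/4}\le Cr^{-1/2}y^{-1/4}.
\]
Third, there are the Lie derivatives in \eqref{eq:twist}. Over $U$ the fiber rotation preserves the coframe, so $X_{\lambda_u}$ enters only through derivatives of $\lambda_u$ along $N$. It contributes at most
\[
 Cr^3R^{-1}u^{-1/10}q\,(1+\ell y)^{-1/2}\le C\frac{r^3}R\,y^{-1/4}.
\]
Away from $U$ the field $X_{\lambda_u}$ is $O_j(\Lambda^{-1})$, and the remaining terms of $\caA$ are $O_j(\Lambda^{-1})$ everywhere. Since $\ell^{1/4}\ge\Lambda^{-1/2}$, they contribute $O_j(\Lambda^{-1/2})\,y^{-1/4}$. So do the terms coming from $\ell-\ell_u$.

The same bounds hold for derivatives along the frame. Indeed, the only large part of $\caA$ is a fiber rotation, and where it is large all the coefficients are rotation invariant. For $y\le2$, the bounds on $\ell$ and $\caA$ show directly that $g'$ is $o(1)$-close to the model on unit balls, after a rotation of the fibers. Thus $\Ein(g')=o(1)\,y^{-1/4}$ over $U\cup\{y\ge y_j\}$.

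Now consider the compact subset of $X$ obtained from $\{y\le y_j^2\}$ by removing the part over $\{|z|<2R\}$. Over this set $g'-(g+g_\Sigma)$ tends to zero with all derivatives as $\Lambda\to\infty$. So the error estimate holds there too, once $\Lambda$ is large.

\emph{The limits.} The overlap of the two regions has width tending to infinity. In the second region the limits are products of limits of $X$ with $\hat\Sigma$, and they are stably Liouville by induction. In the first region, at points with $y$ bounded, the limit is
\begin{itemize}
\item the product of $\hat\Sigma$ and the Calabi metric over $\bbC^k$, if $\ell\to0$;
\item a Calabi metric over $\bbC^k\times\hat\Sigma$, if $\ell$ has a finite positive limit;
\item the Calabi metric over $\bbC^{k+1}$, if $\ell\to\infty$.
\end{itemize}
At points with $y\to\infty$ the holonomy of $\caA$ need not be small in the metric $g'$, so we use the simply connected models of Remark \ref{rem:frames}. They are $\CH^{k+1}\times\bbH^2$, $\bbW_k$ or $\CH^{k+2}$, according as $\ell y$ tends to zero, to a finite positive number, or to infinity. All these spaces are stably Liouville by Propositions \ref{prop:CH}, \ref{prop:poly} and \ref{prop:wall}.

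\emph{The new flat region.} Over $\{|z|<R/2\}$, and near a point with $x=0$, the function $u$ is constant and $\ell$ is comparable to $r$. There $g'$ is a Calabi metric over $\bbC^k\times(\Sigma,\ell g_\Sigma)$ with $\kappa=(0,1/\ell)$, and these data converge to $\bbC^{k+1}$. On a ball whose radius tends to infinity slowly enough, we make the base exactly flat without changing its symplectic form, and we cut off $\kappa$. By Lemma \ref{lem:slow} this preserves admissibility and $(*)$. The required map to $S^1$ is pulled back from $N$. Together with Lemma \ref{lem:start}, this completes the induction.
\end{proof}

\section{Construction of the fillings}\label{sec:topology}

From now on $n\ge2$. We use three $h$-principles.
\begin{enumerate}
\item[(H1)] Every almost contact structure on a closed manifold of dimension at least three is homotopic to an overtwisted contact structure \cite{BEM}.
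\item[(H2)] Let $V$ be a connected almost complex cobordism of dimension at least four between nonempty overtwisted contact manifolds, inducing their almost contact structures. Then $V$ carries a Liouville cobordism structure between these contact structures, whose symplectic form is in the given homotopy class relative to the boundary \cite{EM}.
\item[(H3)] Every formal isocontact embedding of a closed contact manifold of dimension $2n-1\ge3$ into a contact manifold of dimension $2n+1$ is homotopic, through formal isocontact embeddings, to an isocontact embedding \cite{CPP}.
\end{enumerate}
A formal isocontact embedding is a smooth embedding together with a homotopy of its differential, through monomorphisms, to one that pulls back the target contact distribution and its conformal symplectic structure to those of the source.

We apply (H3) in the following form. Suppose that a contact structure $H$ on $M$ is homotopic to an almost contact structure $H'$ given by \eqref{eq:tube} on a tube $B\times D^2$. The homotopy makes the inclusion of $B$ a formal isocontact embedding. By (H3), isotopy extension and the contact neighborhood theorem, we may isotope $H$ so that it equals $H'$ on a thinner tube and is homotopic to $H'$ relative to that tube.

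\begin{prop}\label{prop:handles}
Let $X_0$ be a nondegenerate ACH-Einstein manifold with boundary $M$. Let $W$ be an almost complex cobordism starting from the almost contact manifold $M$ and built from handles of index between $1$ and $2n-1$. Then $X_0\cup W$ carries a nondegenerate ACH-Einstein metric whose CR infinity is in the homotopy class induced by $W$.
\end{prop}

\begin{proof}
It is enough to treat one handle, of index $l$. Inside its attaching region $S^{l-1}\times D^{2n+2-l}$ take $B=S^{l-1}\times S^{2n-l}$, with its standard normal framing. Let $V$ be $B\times[0,1]$ with a $2n$-dimensional $l$-handle attached along $S^{l-1}\times\{\mathrm{pt}\}$. This is a connected cobordism from $B$ to $B'=S^{2n-1}$, and
\[
 W=(M\times[0,1])\cup_{B\times D^2}(V\times D^2).
\]

Let $\partial_1,\partial_2$ be the coordinate fields of $D^2$. The almost complex structure sends $\partial_1$ to a section of an $S^{2n}$-bundle over $V$. This section is homotopic to $\partial_2$, since $V$ has the homotopy type of a complex of dimension less than $2n$. So we may assume that the almost complex structure is a product on $V\times D^2$.

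By (H1) and (H2) we may assume further that its first factor is compatible with a Liouville cobordism structure $\lambda$. By (H3) we can arrange \eqref{eq:tube} for the CR infinity of $X_0$. Now apply Proposition \ref{prop:surgery} (1). The distribution $\ker(d\vartheta+m\lambda)$ projects isomorphically onto $(TV,d\lambda)$. Hence the new contact structure is homotopic to the complex tangencies of the outgoing boundary of $W$.
\end{proof}

We recall Wall's theorem \cite{W}: a connected cobordism of dimension at least six that is 2-connected relative to one end can be built on that end without handles of index at most two. Seen from the other end, a cobordism of dimension $2n+2$ then has only handles of index at most $2n-1$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Wall's theorem, $X$ is obtained from a ball by attaching handles of index between $1$ and $2n-1$. The ball carries the nondegenerate metric of $\CH^{n+1}$. Apply Proposition \ref{prop:handles}.
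\end{proof}

Let $\caE$ be the class of closed connected almost contact manifolds of dimension $2n+1$ for which the conclusion of Theorem \ref{thm:A} holds. It contains the standard sphere. By Proposition \ref{prop:handles} it is closed under connected sums.

\begin{prop}\label{prop:bordism}
Let $M$ be a closed connected almost contact manifold, and let $\pi=\pi_1(M)$. Suppose that $W$ is a stably complex cobordism from a member of $\caE$ to $M$, and that the classifying map $M\to B\pi$ extends over $W$. Then $M\in\caE$.
\end{prop}

\begin{proof}
We may assume that $W$ is connected. We proceed in three stages.

(i) \emph{Suppose that $(W,M)$ is 2-connected.} The map $SO(2n+2)/U(n+1)\to SO/U$ is $(2n+1)$-connected. So on the complement of an interior ball the stable structure comes from an almost complex structure that induces the given structures on both ends. The obstruction to extending it over the ball is stably trivial. It is therefore a multiple of the obstruction $\mathfrak o$ to an almost complex structure on $S^{2n+2}$.

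If $n=2$, then $\mathfrak o=0$. In general, connected sum with a stably parallelized closed manifold of Euler characteristic $e$ changes the obstruction by $(e/2-1)\mathfrak o$; see \cite{Ka,BCS}. For $n\ge3$ we can thus remove it by connected sums with $S^3\times S^{2n-1}$ or $S^4\times S^{2n-2}$, which preserve the connectivity. Wall's theorem and Proposition \ref{prop:handles} show that $M\in\caE$.

(ii) \emph{Suppose that $M$ contains a 2-sphere on which $c_1=1$.} The kernel of the retraction $\pi_1(W)\to\pi$ is normally finitely generated, and we kill it by stably complex surgeries on circles. Then $\pi_2(W,M)$ is a finitely generated $\bbZ\pi$-module and a quotient of $\pi_2(W)$. By subtracting multiples of the given sphere, we can represent its generators by embedded spheres with $c_1=0$. Stably complex surgeries on them make $(W,M)$ 2-connected, and (i) applies.

(iii) \emph{The general case.} Let $E$ be the unit sphere bundle of $\mathcal O(-1)\oplus\bbC^{n-1}$ over $\bbC P^1$. It is simply connected, bounds the disc bundle, and has a section on which $c_1=1$. The group $\Omega^{SU}_{2n+1}$ is finite \cite{St}; let $q$ be its order. By (ii), $M\,\#\,qE\in\caE$.

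In each summand $E$ let $B=S^{2n-1}$ be a fiber, with its standard contact structure. We use (H3), and then Proposition \ref{prop:surgery} (2) with the Calabi metrics over a flat torus $(T^{2n},m\omega)$. If $N$ denotes the circle bundle over the torus for a suitable $m$, we obtain
\[
 M\,\#\,qN'\in\caE,\qquad N'=E^\circ\cup N^\circ.
\]
We claim that $c_1(N')=0$. The canonical bundle of the total space of $\mathcal O(-1)\oplus\bbC^{n-1}$ has a section without zeros and with a simple pole along the fiber containing $B$. In local coordinates it is $dz_1\wedge\dots\wedge dz_n\wedge dz_0/z_0$, where $z_0=re^{i\vartheta}$. It trivializes the determinant bundle over $E^\circ$, and near $B\times S^1$ it is invariant under rotation in $\vartheta$. The determinant bundle over $N^\circ$ also has an invariant trivialization, pulled back from the torus. The two agree up to homotopy because $H^1(B)=0$. This proves the claim.

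Consequently $qN'$ bounds an $SU$-manifold $W'$, which we make 2-connected by surgery. The boundary connected sum of $M\times[0,1]$ and $W'$, suitably oriented, is a stably complex cobordism from $M\,\#\,qN'$ to $M$. It is 2-connected relative to $M$, so (i) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We have $\Omega^U_{2n+1}=0$ \cite{St}. By Proposition \ref{prop:bordism}, every simply connected almost contact manifold of dimension $2n+1$ therefore belongs to $\caE$.

For general $M$, represent generators of $\pi=\pi_1(M)$ by disjoint circles $\gamma_1,\dots,\gamma_l$. Let $\Delta$ be the complement of a ball of $\bbC^n$ in $S^{2n}=\bbC^n\cup\{\infty\}$. Give $S^{2n}\times D^2$ the stable complex structure coming from its standard stable framing. Since $SO/U$ is simply connected, we may identify a neighborhood of each $\gamma_i$ with $\Delta\times S^1$ as a stably complex manifold. Replace these neighborhoods by copies of $S^{2n-1}\times D^2$.

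The resulting manifold $M_0$ is simply connected. Its stable complex structure comes from an almost contact structure that is given by \eqref{eq:tube} on the new tubes, with $B$ a union of standard spheres. Thus $M_0\in\caE$.

Apply (H3), and then Proposition \ref{prop:surgery} (2) with the sequence of Proposition \ref{prop:essential}. For a sufficiently late member of that sequence, with boundary $N$, both $N$ and
\[
 M'=\Big(M\setminus\bigcup_{i=1}^l\Delta\times S^1\Big)\cup\bigcup_{i=1}^lN^\circ
\]
belong to $\caE$. Hence $M''=M'\,\#\,lN\in\caE$.

Let $a\colon N\to S^1$ be the map of Proposition \ref{prop:essential}. We may assume that it is the projection to the fiber over the flat region. Map $M''$ to $B\pi$ as follows. On the part coming from $M$ use the classifying map. On the $i$th copy of $N^\circ$ use $\gamma_i\circ a$. On the $i$th summand $N$ use $\gamma_i\circ\bar a$, where $\bar a$ is the complex conjugate of $a$.

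The projection $S^{2n}\times S^1\to S^1$ is null-bordant. Cutting and pasting therefore gives, in $\Omega^U_{2n+1}(B\pi)$,
\[
 [M'']=[M]+\sum_{i=1}^l(\gamma_i)_*\big([N,a]+[N,\bar a]\big).
\]
The group $\Omega^U_{2n+1}(S^1)$ equals its reduced part, on which conjugation of $S^1$ acts as $-1$. So $[M'']=[M]$, and Proposition \ref{prop:bordism} shows that $M\in\caE$.
\end{proof}

\end{document}
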